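# ISOLATED RATIONAL CURVES ON ELLIPTIC CALABI–YAU THREEFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every elliptic Calabi–Yau threefold the smooth isolated rational curves span the rational second homology, and that they can be chosen disjoint from any given curve. The threefold need not be general in moduli, and its singular fibres are arbitrary. It follows that every such threefold, and every smoothing of a small contraction of one, has a conifold transition to a complex threefold with $b_2=0$. For equidimensional fibrations with a section over a smooth base the curves generate the integral homology, as Reid conjectured.

**Subject Classification.** Primary: 14J32. Secondary: 14J27, 14H45, 14D07.

## 1. Introduction

We work over $\mathbb C$. A *Calabi–Yau threefold* is a smooth projective threefold $X$ with trivial canonical bundle and finite fundamental group. It is *elliptic* if it has a morphism with connected fibres onto a normal projective surface. The general fibre then has genus one. We do not assume that there is a section.

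**Definition 1.1.** A smooth rational curve $C\subset X$ is *isolated* if $H^0(N_{C/X})=0$, or equivalently if $N_{C/X}\cong\mathcal O(-1)\oplus\mathcal O(-1)$.

**Remark 1.2.** Suppose that $C_1,\dots,C_r$ are disjoint isolated rational curves which span $H_2(X,\mathbb Q)$ and satisfy a linear relation with no zero coefficient. By Clemens and Friedman ([10], see also [11]) one can contract them and smooth the resulting nodes. This *conifold transition* gives a compact complex threefold with trivial canonical bundle and $b_2=0$.

Reid's conjecture ([21], see also [22]) has two parts. The first is that every simply connected $X$, possibly after a deformation or a birational modification, contains such curves generating $H_2(X,\mathbb Z)$. The second is that the resulting threefolds with given $b_3$ form one irreducible family.

Our main result concerns the first part.

**Theorem 1.3.** *Let $X$ be an elliptic Calabi–Yau threefold, and let $Z\subset X$ be a closed subset of dimension at most one.*

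*i.) The isolated smooth rational curves disjoint from $Z$ span $H_2(X,\mathbb Q)$.*

*ii.) If the base is smooth, the fibration has a rational section, and no divisor is mapped to a point, then these curves generate $H_2(X,\mathbb Z)$.*

**Corollary 1.4.** *Let $X'$ be an elliptic Calabi–Yau threefold $X$, or a nearby smoothing of a small contraction of such an $X$. Then $X'$ has a conifold transition to a threefold $Y$ with $b_2(Y)=0$. If $X$ is as in ii.) and $X'$ is simply connected, then $Y$ can be taken diffeomorphic to a connected sum of copies of $S^3\times S^3$.*

**Remark 1.5.** No deformation of $X$ is needed, so rigid threefolds are included. The curves are Zariski dense: if they all lay in a divisor, they would all meet a hyperplane section $Z$ of it. Finiteness of $\pi_1(X)$ is necessary. Otherwise $X$ is covered by an abelian threefold or by the product of a $K3$-surface and an elliptic curve, and no rational curve is isolated.

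We do not prove integral generation outside case ii.). We say nothing about the second part of Reid's conjecture, or about Clemens' finiteness conjecture.

In paragraph 2 we choose a birational model of the fibration and show that certain sheaves on its base are negative. In paragraph 3 we construct rational curves in the base with prescribed tangencies to the discriminant. Such a curve moves in a family whose dimension equals the geometric genus of the elliptic surface above it. In paragraph 4 we use this to produce sections of these surfaces, and show that they can be chosen embedded in $X$, isolated and disjoint from $Z$. We prove Theorem 1.3 in paragraph 5 and Corollary 1.4 in paragraph 6.

Isolated rational curves of unbounded degree were found on the general quintic by Clemens [6], and in every degree by Katz [16]. Ekedahl, Johnsen and Sommervoll [8] treated general members of sixteen $K3$-fibered families, and carried their curves through determinantal contractions. We borrow that last step. These constructions use the moduli of a particular family, as do the examples of Lu and Tian [19].

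Elliptic Calabi–Yau manifolds were known to contain rational curves [7], but the obvious ones lie in singular fibres and move. Elliptic threefolds account for more than 99 percent of the 7890 complete intersection types in products of projective spaces [2]. Up to flops they also account for all but 29223 of the roughly 474 million reflexive polytopes [15]. Transitions between these and the remaining examples are studied in [3].

Our existence argument uses Green's density criterion ([24], Chapter 5). Voisin [23] applied it to ample surfaces in Calabi–Yau threefolds, where the same equality of dimensions holds. Greer [13] counted sections over lines in Weierstrass fibrations by Noether–Lefschetz theory.

## 2. Some basic theory of elliptic Calabi–Yau threefolds

Fix an elliptic Calabi–Yau threefold $X\to B_0$ with volume form $\Omega$.

**Lemma 2.1.** *There are a projective klt surface $B$, a smooth open subset $B^\circ$ with finite complement, and a flat projective morphism $f:X^\circ\to B^\circ$ birational to $X\to B_0$, such that $X^\circ$ is smooth and isomorphic to $X$ in codimension one. In case ii.) one can take $B=B_0$.*

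*Proof.* Each of the finitely many divisors of $X$ that are mapped to points induces a divisorial valuation of $\mathbb C(B_0)$. The canonical bundle formula [1] gives a klt boundary on $B_0$ for which these valuations have log discrepancy at most one. Extract exactly these valuations ([4], Corollary 1.4.3), and call the result $B$.

Over the complement of a finite set, let $X^\circ$ be the relatively minimal regular model of the generic fibre. The form $\Omega$ is regular on $X^\circ$. Above each curve $\Gamma\subset B$ there is a divisor of $X$. Since $\Omega$ has order zero along it, it is also a divisor on $X^\circ$. By relative minimality the part of $\operatorname{div}\Omega$ over $\Gamma$ is a rational multiple of $f^*\Gamma$, so it is zero. Hence $X$ and $X^\circ$ have the same divisors. ∎

We identify $H_2(X^\circ)$ with $H_2(X)$. We enlarge $Z$ so that $X\setminus Z$ is an open subset of $X^\circ$, and we freely remove finite sets from $B^\circ$. Thus we may assume that the discriminant $\Delta\subset B^\circ$ is a smooth curve. We may also assume that the image of $df$ contains $T_b\Delta$ at every point above every $b\in\Delta$.

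The preimage of a curve transversal to $\Delta$ is then a smooth surface, whose canonical bundle is pulled back from the curve. So its fibres are non-multiple Kodaira fibres. In particular, above each component $\Gamma$ of $\Delta$ there is a divisor $D_\Gamma$ of multiplicity one in $f^*\Gamma$.

**Lemma 2.2.** *Let $L$ be a line bundle on $B^\circ$ with a nonzero map $f^*L\to\Omega^p_{X^\circ}$, where $p=1$ or $2$. Then $L\cdot\alpha<0$ for every ample class $\alpha$ on $B$.*

*Proof.* Extend $f^*L$ to a line bundle $L'\subset\Omega^p_X$. Every torsion free quotient of $\Omega_X^p$ has pseudoeffective determinant [5], so $-L'$ is pseudoeffective.

Let $G\subset B$ be a general very ample curve. A general hyperplane section of $f^{-1}(G)$ is a complete curve in $X\setminus Z$ that moves in a covering family. Hence $L\cdot G\le0$, and $-L$ is pseudoeffective.

If $L$ were numerically trivial, then $L$ and $L'$ would be torsion. The universal cover of $X$ would then carry a nonzero holomorphic $p$-form, which is impossible. ∎

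Let $j$ be the $j$-invariant of the fibres, and put
$$\mathcal F=\{\xi\in T_{B^\circ}(-\log\Delta)\mid \xi(j)=0\}.$$
We may assume that this is a subbundle. Its rank is two if $j$ is constant, and one otherwise.

**Lemma 2.3.** *There is an injective map $f^*\mathcal F\to T_{X^\circ}$. Consequently $\det\mathcal F$ and all line bundles contained in $\mathcal F$ have negative degree on ample classes.*

*Proof.* Fix a divisor $A$ of degree $d>0$ on the generic fibre. After a base extension, choose an origin $o$ with $A-do$ torsion, and a Weierstrass equation $y^2=x^3+g_2x+g_3$ with discriminant $\delta$. For $\xi\in\mathcal F$ put $h=\xi(\delta)/12\delta$. Then $\xi g_2=4hg_2$ and $\xi g_3=6hg_3$, so
$$\xi+2hx\,\partial_x+3hy\,\partial_y$$
is a lift of $\xi$, linear in $\xi$. It is the only lift tangent to $o$. Its flow respects the group law, so it is tangent to all torsion sections. It is therefore independent of $o$, and is a rational vector field on $X^\circ$.

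We check regularity étale locally at the generic point of a curve in $B^\circ$. There is a local section $o'$. A multiple of $A-do'$ lies in the identity component of the Néron model, which is divisible. So $o$ can be chosen to be a local section as well.

For the minimal Weierstrass equation, $h$ is regular because $\xi$ is tangent to $\Delta$. The Weierstrass model has canonical singularities and $X^\circ$ is a crepant resolution of it. The contraction of our vector field with $\Omega$ extends to this resolution by [12]. Hence so does the vector field.

The last assertion follows from Lemma 2.2, since $T_X\cong\Omega^2_X$ and $\wedge^2T_X\cong\Omega^1_X$. ∎

## 3. Rational curves in the base

A map $u:\mathbb P^1\to B^\circ$ is *very free* if $u^*T_B$ is ample. We use the standard deformation and smoothing theory of such curves [18].

**Lemma 3.1.** *The classes of very free curves in $B^\circ$ span $\operatorname{Pic}(B)_{\mathbb Q}$. If $B$ is smooth they generate $\operatorname{Pic}(B)$. The same holds for the very free curves with ample class.*

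*Proof.* By Lemma 2.2, $K_B$ is not pseudoeffective. The minimal model program leaves two cases.

*Case 1: there is a morphism $\psi:B\to\mathbb P^1$ with general fibre $\mathbb P^1$.* Let $m_c$ be the least multiplicity of a component of $\psi^*c$. Lemma 2.2, applied to the saturation of $\psi^*K_{\mathbb P^1}$ in $\Omega^1_B$, gives $\sum(1-1/m_c)<2$. So there is a cover $\phi:\mathbb P^1\to\mathbb P^1$ whose ramification indices $e_q$ over each $c$ are divisible by $m_c$, namely a quotient by a finite subgroup of $PGL_2$.

Let $\Xi$ be a nonempty finite set outside which the fibres of $\psi$ are smooth and contained in $B^\circ$. After a further cover, each $c\in\Xi$ has a preimage $q$ with $e_q$ divisible by all the multiplicities in $\psi^*c$.

For each $q\in\phi^{-1}(\Xi)$ choose a fibre component $E_q$ whose multiplicity divides $e_q$, and a local lift of $\phi$ through a general point of $E_q$. The surface is birationally a product. Lagrange interpolation therefore gives global lifts which approximate these local lifts to high order and pass through two general points. They lie in $B^\circ$, and a general one is very free.

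Let $M$ be orthogonal to all very free classes. The union of a very free curve and a general fibre can be smoothed, so $M$ is orthogonal to the fibres. Write $M=\sum a_EE$ with $E$ over $\Xi$. Then $\sum_q e_qa_{E_q}/\operatorname{mult}E_q=0$ for all choices. Changing a single $E_q$ shows that $a_E/\operatorname{mult}E$ is constant on each fibre. So $M$ is a multiple of the fibre class, and $M=0$.

*Case 2: there is a birational morphism $B\to B_1$ to a log del Pezzo surface of Picard number one.* The smooth locus of $B_1$ is strongly rationally connected ([17]; [26], Theorem 1.4). It suffices to find, for each exceptional curve $E$, a very free curve in $B^\circ$ meeting $E$ and no other exceptional curve.

Let $y$ be the image of $E$, and let $\mathcal B$ be the canonical smooth stack of $B_1$. A limit of very free curves is a twisted stable map joining $y$ to a general point, with untwisted markings. Theorem 3.6 of [26] replaces it by a very free map $\mathbb P^1\to\mathcal B$ sending $0$ to $y$.

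Compose this map with $s\mapsto s^n$, where $n\gg r\gg0$. Its deformations realize every $r$-jet at $0$ close to the constant one. With that jet fixed, they still pass through two general points.

Now take an arc transversal to $E$ at a general point. After a ramified reparametrization it lifts to $\mathcal B$, and after rescaling its $r$-jet is small. A general curve with this jet gives the required curve in $B^\circ$.

If $B$ is smooth it is a rational surface. Integral generation is clear for minimal rational surfaces. It is preserved by blowing up, since some very free curve passes smoothly through the centre.

Finally, the sum of a spanning set of nef classes is ample, and we may add this sum to any very free class. ∎

Call a bundle on $\mathbb P^1$ *negative* if it has no nonzero sections. The next proof uses the Grauert–Mülich argument, as in [20].

**Lemma 3.2.** *Let $u$ be very free with ample class. For all large $n$, some chain of $n$ deformations of $u$ has a very free smoothing on which $\mathcal F$ is negative.*

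*Proof.* If $\mathcal F$ is negative on a general deformation of $u$, use semicontinuity. Otherwise, by Lemma 2.3, its general splitting type is $\mathcal O(a)\oplus\mathcal O(b)$ with $a\ge0$ and $a+b<0$.

Suppose that the line $\mathcal O(a)$ at a point did not depend on the curve through the point. We would get a line bundle in $\mathcal F$ of degree $a$, against Lemma 2.3. So we can form a chain of $n$ general curves such that the two lines differ at each node. Every line subbundle of $\mathcal F$ on this chain has degree at most
$$\lceil n/2\rceil a+\lfloor n/2\rfloor b,\tag{3.1}$$
which is negative for large $n$.

Suppose that the general smoothing has type $(a',b')$ with $a'\ge0$. Then $b'-a'\le-2$. The summand $\mathcal O(a')$ lifts these curves to the bundle $\mathbb P(\mathcal F)$ of lines.

On such a curve, the kernel of $H^0(T_B)\otimes\mathcal O\to T_B$ is a sum of copies of $\mathcal O(-1)$. It has no nonzero map to the vertical tangent bundle $\mathcal O(b'-a')$. Hence the lifts sweep out a surface in $\mathbb P(\mathcal F)$.

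This surface is finite over the complement of a finite subset of $B^\circ$, which a general chain avoids. So in a one-parameter smoothing the lift extends over the chain. This gives a line subbundle of degree $a'\ge0$ on the chain, contradicting (3.1). ∎

**Definition 3.3.** Let $D_1,\dots,D_r$ be prime divisors of $X^\circ$ over components $\Gamma_i$ of $\Delta$. Repetitions and $r=0$ are allowed. Let $k_i$ be the multiplicity of $D_i$ in $f^*\Gamma_i$, and put $N=6+\sum(k_i+1)$.

Let $H$ be the space of maps $u:\mathbb P^1\to B^\circ$ with distinct marked points $p_i$ such that $u^*\Gamma_i\ge k_ip_i$, all summands of $u^*T_B$ have degree $\ge N$, and all summands of $u^*\mathcal F$ have degree $\le-N$. An *admissible curve* of type $(D_1,\dots,D_r)$ is a general member of a component of $H$.

To construct one, take $u_0$ as given by Lemma 3.2, transversal to $\Delta$. Compose it with a polynomial that has a point of ramification index $k_i$ over a point of $u_0^{-1}(\Gamma_i)$, for each $i$, and deform. Thus admissible curves of every type exist in every sufficiently large multiple of the class of $u_0$.

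By the positivity of $u^*T_B$, the jets of $u$ at the $p_i$ and at a few other points vary independently. So $H$ is smooth, and an admissible curve is an immersion whose only singularities are nodes off $\Delta$. It has contact exactly $k_i$ with $\Gamma_i$ at a general point of $\Gamma_i$, and is transversal to $\Delta$ elsewhere. The tangent space of $H/PGL_2$ is $H^0(\mathcal N)$, where
$$\mathcal N=N_u\Big(-\sum(k_i-1)p_i\Big)\cong\mathcal O(m-1)$$
and $N_u$ is the normal bundle. Here $m\ge3$.

## 4. Existence of isolated rational curves

Let $U$ be a small $m$-dimensional ball in $H$, transversal to the $PGL_2$-orbit of an admissible curve. For $u\in U$ let $\pi:S=S_u\to\mathbb P^1$ be the relatively minimal model of the pullback of $f$. These surfaces form a smooth projective family $\mathcal S\to U$ with a constant configuration of singular fibres. There is a meromorphic map $g:\mathcal S\dashrightarrow X$.

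**Lemma 4.1.** *We have $K_S=\pi^*\mathcal N$, and $S$ has no multiple fibres. Wherever $g$ is defined it is a submersion, and along $S$ the kernel of $dg$ is $\pi^*\mathcal O(-1)^{m-1}$.*

*Proof.* The form $g^*\Omega$ is holomorphic on $\mathcal S$. Contraction with $v\in T_uU=H^0(\mathcal N)$ gives a holomorphic $2$-form $\omega_v$ on $S$. Away from the $p_i$, the surface $S$ is the fibre product, and $v\mapsto\omega_v$ is the adjunction isomorphism $\pi^*\mathcal N\cong K_S$.

Near a general point of $D_i$ choose coordinates $(y,z,b)$ with $f=(t,b)=(y^k,b)$, where $k=k_i$. The curve is $t=h(b,u)^k$, where $h$ has a simple zero. One sheet of the fibre product is $y=h(b,u)$.

On this sheet $\omega_v$ is a unit times $\partial_vh\,dz\wedge db$, while the normal component of $v$ is $kh^{k-1}\partial_vh$. So if $v$ generates $\mathcal N$ at $p_i$, then $\omega_v$ does not vanish along the curve $y=h=0$. This curve is therefore not exceptional over $S$. It is a component $\Theta_i$ of multiplicity one of the fibre over $p_i$. The first assertion follows.

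The forms $\omega_v$ generate $K_S$. Hence $dg$ has rank three and is injective on $T_S$. Its kernel is that of $H^0(\mathcal N)\otimes\mathcal O\to\pi^*\mathcal N$. ∎

So $S$ is simply connected with $p_g=m$. Let $\Lambda=H^2(S,\mathbb Z)$, let $e\in\Lambda$ be the fibre class, and let $T$ be the span of the fibre components. Let $V\subset\Lambda$ be the orthogonal complement of $T$ and of a relatively ample class on $\mathcal S$.

We call $\lambda\in\Lambda$ a *section class* if $\lambda\cdot e=1$, $\lambda^2=-m-1$, and $\lambda$ is nonnegative on all fibre components. Such a class picks out one component of multiplicity one in each fibre. For $\mu\in T^\perp$,
$$\lambda_\mu=\lambda+\mu-(\lambda\cdot\mu+\mu^2/2)\,e\tag{4.1}$$
is again a section class.

**Lemma 4.2.** *A section class of type $(1,1)$ is the class of a section. There is a constant $\kappa$, depending only on $f$, such that any choice of components of multiplicity one comes from a section class after a change in at most $\kappa$ fibres.*

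*Proof.* Let $\Phi$ be the discriminant group of $T/\mathbb Ze$. It is the sum of the component groups of the fibres. By Kodaira's classification, the choices of components are a set of representatives for the linear forms on $T$ with value $1$ on $e$, modulo those given by elements of $T$.

An algebraic section class is the class of a section plus an element of $T$. By the preceding remark this element is a multiple of $e$. Comparing squares shows that it is zero.

Since $\Lambda$ is unimodular and $e$ is primitive, the choices that occur form a coset of a subgroup of $\Phi$ of index $|T_{\rm sat}/T|$. The group $T_{\rm sat}/T$ embeds in $\Phi$, whose exponent is bounded in terms of $f$. It also embeds in the torsion of the Jacobian of the generic fibre, so it has two generators. Hence the index is bounded, and the quotient is generated by a bounded number of the summands of $\Phi$. ∎

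By Lemma 4.1, the set $W\subset\mathcal S$ where $g$ is undefined or takes values in $Z$ has codimension at least two. As our curve is general, we may assume that $W$ is a finite union of sections over $U$. In particular $g$ induces a map $g_*:\Lambda=H_2(S\setminus W)\to H_2(X,\mathbb Z)$. The main result of this paragraph is the following.

**Theorem 4.3.** *Let $\lambda$ be a section class and $n$ a positive integer. There is an isolated smooth rational curve in $X$, disjoint from $Z$, whose class is congruent to $g_*\lambda$ modulo $n$.*

We need three lemmas. Let $R=\bigoplus_dH^0(\mathbb P^1,\mathcal O(d))$. We identify both $T_uU$ and $H^0(K_S)$ with $R_{m-1}$.

**Lemma 4.4.** *For each $u\in U$ there is an ideal $J\subset R$, generated by two coprime forms of degree at least $m+5$, with the following property. Let $E$ be an effective divisor on $\mathbb P^1$, let $v_l\in T_uU$, and let $\omega_l\in H^0(\mathcal N(E))$. If $\sum v_l\otimes\omega_l$ lifts to a section of $T_{\mathcal S}|_S\otimes\pi^*\mathcal N(E)$, then $\sum v_l\omega_l\in J$.*

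*Proof.* Apply the differential of the morphism $\mathcal S\to B$ to such a lift. We get a section $\eta$ of $u^*T_B\otimes\mathcal N(E)$ with normal component $\sum v_l\omega_l$.

Away from the $p_i$, the section $\eta$ lifts to $T_{X^\circ}$ along entire fibres. At a smooth fibre this gives $\eta(j)=0$. At a critical point of $f$ it shows that $\eta$ is tangent to $\Delta$.

So $\eta$ is a section of $\mathcal G\otimes\mathcal N(E)$. Here $\mathcal G\subset u^*T_B$ consists of the sections that lie in $u^*\mathcal F$ away from the $p_i$ and have normal component in $\mathcal N$.

We have $\mathcal G\subset u^*\mathcal F(\sum k_ip_i)$, so the summands of $\mathcal G$ have degree at most $-6$. The map $\mathcal G\to\mathcal N$ is thus given by one or two forms of degree at least $m+5$. If the rank is two, this map is surjective and the forms are coprime. If the rank is one, we enlarge the ideal by general forms of high degree. ∎

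The ring $R/J$ is Gorenstein with socle degree at least $2m+8$, and $J$ vanishes in degrees at most $m+4$. This has two consequences.

(a) There is a linear form $\ell$ on $(R/J)_{2m-2}$ such that $\ell(v\omega)$ is a nondegenerate pairing on $R_{m-1}$. This follows from the strong Lefschetz property in two variables ([14], Proposition 4.4).

(b) If $w$ has degree at most $m+4$ and $wR_{m-1}\subset J$, then $w=0$. This follows from Gorenstein duality.

**Lemma 4.5.** *There are an open cone $\mathcal C\subset\Lambda_{\mathbb C}$ meeting $V_{\mathbb R}$, and a holomorphic map $\xi\mapsto u(\xi)$ from $\mathcal C$ to $U$, homogeneous of degree zero, such that $u(\xi)$ is a nondegenerate solution of the $m$ equations $\xi\cdot H^0(K_{S_u})=0$.*

*Proof.* At the centre of $U$, consider the derivative of the period map,
$$T_uU\otimes H^0(K_S)\longrightarrow H^1(T_S\otimes K_S)=H^{1,1}(S).$$
Its image lies in $V^{1,1}$. Its kernel consists of the tensors that lift as in Lemma 4.4, with $E=0$. So the pairing in (a) factors through this map, and is given by a class $\mu\in V^{1,1}$.

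Nondegeneracy is a Zariski open condition on $\mu$, so we may take $\mu$ real. Now apply the implicit function theorem at $\xi=\mu$. ∎

Fix a section class $\lambda$. For $\mu\in V$ with $\lambda+\mu\in\mathcal C$, Lemma 4.2 gives a section $C_\mu$ of class $\lambda_\mu$ on the surface $S_{u(\lambda+\mu)}$. We must avoid finitely many *coincidences*, of two kinds:

I. $C_\mu$ passes through a given point $z$ of $W$, lying over $x\in\mathbb P^1$.

II. For a given node $u(x)=u(x')$, the points $C_\mu(x)$ and $C_\mu(x')$ have the same image in $X^\circ$.

In case I we may assume that $z$ is a smooth point of the fibre, on the component picked out by $\lambda$.

We translate each coincidence into a condition on periods. Put $E=x$ in case I and $E=x+x'$ in case II, and let $F=\pi^*E$. Choose $\omega(u)\in H^0(K_S(F))$, holomorphic in $u$, with nonzero residue. In case II we require opposite residues on the two fibres. This is possible because $H^1(\mathcal N)=0$.

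Let $\hat S$ be the blowup of $z$ in case I. In case II it is the blowup of one point of $\pi^{-1}(x)$ and of the corresponding point of $\pi^{-1}(x')$. Let $\varepsilon$ be the class of the exceptional divisor, and $\hat F$ the strict transform of $F$.

If the coincidence occurs, then $\lambda_\mu-\varepsilon$ has a lift to $H_2(\hat S\setminus\hat F,\mathbb Z)$ on which $\omega$ has period zero. In case I, take the strict transform of $C_\mu$. In case II, join $C_\mu$ to the exceptional curves by tubes over the same path in the two fibres. The holomorphic parts contribute nothing to the period, and the two tubes cancel.

Two lifts of a class differ by a tube over a $1$-cycle in $F$. The periods of these tubes form a discrete subgroup of $\mathbb C$. Its rank $\rho$ is $2$, $1$ or $0$ according as the fibres in $F$ are smooth, multiplicative or additive. Choose tubes $\tau_1,\dots,\tau_\rho$ giving a basis. Choose real linear isomorphisms $\beta_u:\mathbb C\to\mathbb R^2$, real analytic in $u$, which send their periods to the standard basis of $L=\mathbb Z^\rho\times0$.

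Fix a lift $\tilde\lambda$ of $\lambda-\varepsilon$, and a linear lift $\mu\mapsto\tilde\mu$ from $V$ to $H_2(S\setminus F,\mathbb Z)$. For real $\xi=a\lambda+\mu\in\mathcal C$ put
$$P(\xi)=\beta_{u(\xi)}\Big(\int_{a\tilde\lambda+\tilde\mu}\omega(u(\xi))\Big).$$
This function is real analytic and homogeneous of degree one. The class $e$ lifts to a fibre, which has period zero. So *the coincidence can occur only if $P(\lambda+\mu)\in L$.*

**Lemma 4.6.** *For $\mu_0$ outside a meagre subset of $\mathcal C\cap V_{\mathbb R}$, we have $dP_{\mu_0}(V)\not\subset L_{\mathbb Q}$.*

*Proof.* Suppose not. By Baire's theorem, $dP|_{V_{\mathbb R}}$ is constant on an open subset of $V_{\mathbb R}$, with values in $L_{\mathbb R}$. By homogeneity $P$ is linear there. After changing the lift $\tilde\mu$ by real multiples of the $\tau_l$, we get $\int_{\tilde\mu}\omega(u(\mu))=0$. This identity extends to an open subset of $V_{\mathbb C}$.

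The map $\mu\mapsto u(\mu)$ on $V_{\mathbb C}$ is a submersion, and its fibre over $u$ is open in the annihilator of $H^{2,0}(S_u)$. So for $u$ in an open set, the linear form $\mu\mapsto\int_{\tilde\mu}\omega(u)$ is given by a holomorphic $2$-form. Subtract this form from $\omega$.

The group $H_2(S\setminus F,\mathbb R)$ is spanned by the $\tilde\mu$, components of other fibres, and tubes. Now $\omega$ has nonzero periods only on the tubes. If $\rho>0$, rescale $\omega$ so that its period on $\tau_1$ is constant. Then
$$\nabla_v[\omega]=0\quad\text{in }H^2(S\setminus F,\mathbb C)\tag{4.2}$$
for all $v$ in some hyperplane $Q\subset T_uU$.

Blow up the family minimally, to $\mathcal S'$, so that the support $F'$ of $F$ has normal crossings. Inspection of the Kodaira fibres gives $K_{S'}+F'\le\pi^*\mathcal N+F$. The complex $\Omega^\bullet_{S'}(\log F')(F)$ computes the cohomology of $S\setminus F$ ([9], §2).

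We have $H^1(\mathcal O_{S'}(F))=0$, because $R^1\pi_*\mathcal O=\mathcal O(-m-1)$. So the second hypercohomology of the part of the complex in degrees $\ge1$ injects into $H^2(S\setminus F)$. By the usual formula for the Gauss–Manin connection, $\nabla_v[\omega]$ lies in this part. Its image in $H^1(\Omega^1_{S'}(\log F')(F))$ is the contraction of $\omega$ with the Kodaira–Spencer class of $v$.

By (4.2) this contraction vanishes. So $v\otimes\omega$ lifts to a section of $T_{\mathcal S'}|_{S'}\otimes K_{S'}(F'+F)$, and hence to a section of $T_{\mathcal S}|_S\otimes\pi^*\mathcal N(2E)$. Lemma 4.4 gives $\omega Q\subset J$, where $\omega$ is regarded as a nonzero form of degree at most $m+3$.

For a hyperplane $Q\subset R_{m-1}$, either $QR_1=R_m$, or $Q=tR_{m-2}$ for a linear form $t$. In both cases $t\omega R_{m-1}\subset J$ for some nonzero linear form $t$. This contradicts (b). ∎

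*Proof of Theorem 4.3.* Let $(P_1,L_1),\dots,(P_q,L_q)$ belong to the possible coincidences. Choose $\mu_0$ as in Lemma 4.6 for all of them. Then choose $\nu\in2nV$ with $(dP_i)_{\mu_0}(\nu)\notin(L_i)_{\mathbb Q}$ for all $i$.

Let $\mu\in2nV$ tend to infinity in the direction of $\mu_0$. Since $dP_i$ is homogeneous of degree zero, for $0\le s<s'\le q$ we have
$$P_i(\lambda+\mu+s'\nu)-P_i(\lambda+\mu+s\nu)\longrightarrow(s'-s)(dP_i)_{\mu_0}(\nu)\notin L_i.$$
So for large $\mu$, each coincidence occurs for at most one of the $q+1$ sections $C_{\mu+s\nu}$. One of these sections, say $C$, has none.

Since $u$ is a nodal immersion, $g$ embeds $C$ in $X\setminus Z$. By (4.1) its class is congruent to $\lambda$ modulo $n$.

By the nondegeneracy in Lemma 4.5, the class of $C$ does not stay of type $(1,1)$ to first order in any direction in $U$. Moreover $C^2<0$. Hence $H^0(N_{C/\mathcal S})=0$. Lemma 4.1 gives an exact sequence
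$$0\longrightarrow\mathcal O(-1)^{m-1}\longrightarrow N_{C/\mathcal S}\longrightarrow N_{g(C)/X}\longrightarrow0.$$
Therefore $H^0(N_{g(C)/X})=0$. ∎

## 5. The homology classes of the curves

Let $\mathcal A\subset H_2(X,\mathbb Z)$ be the subgroup generated by the isolated smooth rational curves disjoint from $Z$.

*Proof of Theorem 1.3 i.).* Let $M\in H^2(X,\mathbb Z)=\operatorname{Pic}(X)$ vanish on $\mathcal A$. By Theorem 4.3, $g^*M$ vanishes on all section classes, for every admissible curve. Formula (4.1) then shows that $g^*M$ is orthogonal to $e$ and to $V$, so it lies in $T_{\mathbb Q}$.

Thus a multiple of $M$ is trivial on the general fibre of $f$. We can write
$$M\sim_{\mathbb Q}f^*M_B+\sum a_DD,$$
where $D$ runs through the divisors over $\Delta$ other than the $D_\Gamma$.

Take an admissible curve $u$ of type $(D,\dots,D)$ with $r$ entries. Choose the component $\Theta_i$ over each $p_i$, and a component of the appropriate $D_\Gamma$ over every other point of $u^{-1}(\Delta)$. By Lemma 4.2, some section class agrees with this choice in all but $\kappa$ fibres. The contribution of a single fibre to its intersection with $g^*(\sum a_DD)$ is bounded. Hence
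$$|M_B\cdot[u]+ra_D|\le c,$$
with $c$ independent of $u$ and $r$.

First take $r=0$, and let $[u]$ run through large multiples of an ample very free class. Lemmas 3.1 and 3.2 give $M_B=0$. Then let $r$ tend to infinity, to get $a_D=0$. So $M$ is torsion. ∎

*Proof of Theorem 1.3 ii.).* We may assume that the section $\sigma$ is regular on $B^\circ$, and that $D_\Gamma$ is the divisor over $\Gamma$ which it meets. By i.), $\mathcal A$ has finite index. So by Theorem 4.3 it contains $g_*\lambda$ for every section class $\lambda$.

In particular $\mathcal A$ contains the class of every continuous section of $S$ that is holomorphic near the singular fibres. Indeed, the normal bundle of such a section is the vertical tangent bundle, of degree $-m-1$.

Taking $\sigma$ itself and using Lemmas 3.1 and 3.2, we get $\sigma_*H_2(B,\mathbb Z)\subset\mathcal A$. Put $B'=B^\circ\setminus\Delta$ and $X''=f^{-1}(B')$. Let $\mathcal H$ be the local system formed by the groups $H_1$ of the fibres.

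*Step 1: the fibre class lies in $\mathcal A$.* Take an admissible curve with $r=0$, a general point $q\in\mathbb P^1$, and arcs from $q$ to the points below the singular fibres, disjoint except at $q$. The classes in $\mathcal H_q$ that vanish along these arcs generate $\mathcal H_q$, because $S$ is simply connected and has a section. So the intersection numbers $\langle\gamma,\gamma'\rangle$ of classes vanishing along two different arcs have greatest common divisor one.

Pull $S$ back by a double cover branched at $q$ and at another general point. This surface deforms, without change of topology, to the surface over an admissible curve. The two arcs lift to arcs that join singular fibres and cross once.

Twist $\sigma$ across strips around these arcs by $\gamma$ and by $\gamma'$. The twisted sections extend over the ends of the arcs. Indeed, a vanishing class is torsion in the coinvariants of the local monodromy, and such classes are realized by local holomorphic sections.

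We get continuous sections $\sigma_1,\sigma_2$, and their fibrewise sum $\sigma_{12}$. The cycle $\sigma_{12}-\sigma_1-\sigma_2+\sigma$ is supported over the square where the strips cross, and its class is $\pm\langle\gamma,\gamma'\rangle e$. Hence $g_*e\in\mathcal A$.

*Step 2: the image of $H_2(X'')$ lies in $\mathcal A$.* Admissible curves of any type can be chosen with $\pi_1(u^{-1}B')\to\pi_1(B')$ surjective. By Zariski's theorem this holds for the transform of a general line under a birational map $\mathbb P^2\dashrightarrow B$. The property survives deformation, smoothing of unions, and composition with a polynomial when $\infty$ is mapped into $B'$.

Take such a curve with $r=0$. Then $H_1(u^{-1}B',\mathcal H)\to H_1(B',\mathcal H)$ is onto. By the Leray spectral sequence, $H_2(X'')$ is generated by $\sigma_*H_2(B')$, the fibre class, and classes $\mu$ carried by the smooth fibres of $S$. Such a $\mu$ lies in $T^\perp$, so $g_*\mu\in\mathcal A$ by (4.1) and Step 1.

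*Step 3.* Let $\beta\in H_2(X,\mathbb Z)$. As $\mathcal A$ has finite index, we may assume that $n_D=\beta\cdot D\ge0$ for all divisors $D$ over $\Delta$. Choose an admissible curve, surjective on fundamental groups, whose type contains each $D\ne D_\Gamma$ exactly $n_D$ times.

After adding an element of $\sigma_*H_2(B)$ to $\beta$, we have $f_*\beta=[u]$. Then $\beta\cdot D_\Gamma$ is the number of unmarked points of $u^{-1}(\Gamma)$.

Choose local sections of $S$ through general points of the $\Theta_i$, and use $\sigma$ near the other points of $u^{-1}(\Delta)$. Their boundaries are meridians of divisors, and each $D$ occurs $\beta\cdot D$ times. So their sum is zero in
$$H_1(X'')=H_1(B')\oplus H_0(B',\mathcal H).$$
The second component of this sum is the obstruction to joining the local sections to a continuous section, since $H_0(u^{-1}B',\mathcal H)=H_0(B',\mathcal H)$.

So there is a class $\beta'\in\mathcal A$ with $\beta'\cdot D=\beta\cdot D$ for all $D$ over $\Delta$. Then $\beta-\beta'$ comes from $H_2(X'')$, and Step 2 finishes the proof. ∎

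## 6. Conifold transitions

*Proof of Corollary 1.4.* Let $X\to X_0$ be the small contraction, possibly the identity, and let $Z_0$ be its exceptional locus. Apply Theorem 1.3 repeatedly, taking for $Z$ the union of $Z_0$ and the curves already chosen. We get two finite sets of isolated rational curves, each spanning $H_2(X,\mathbb Q)$. All these curves are disjoint from each other and from $Z_0$. In case ii.) each set can be chosen to generate $H_2(X,\mathbb Z)$.

These curves lie in the smooth locus of $X_0$ and have $H^1(N)=0$. So they deform to disjoint isolated curves on a nearby smoothing $X'$. The Milnor fibres are Stein threefolds and have no $H^4$. Hence the map
$$H_2(X)=H_2(X\setminus Z_0)\longrightarrow H_2(X')$$
is surjective, and each of the two sets still spans, respectively generates.

Every curve is in the span of the others, so there is a relation with no zero coefficient. By Remark 1.2 we obtain $Y$. It satisfies $\pi_1(Y)=\pi_1(X')$, and $H_2(Y,\mathbb Z)$ is the quotient of $H_2(X',\mathbb Z)$ by the classes of the curves. If both groups vanish, $Y$ is a connected sum of copies of $S^3\times S^3$ by [25]. ∎

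**Remark 6.1.** Because $Z$ is arbitrary, the conclusions of Theorem 1.3 pass to every Calabi–Yau threefold birational to $X$. The sixteen types of [8] are among the smoothings in Corollary 1.4. Each of them has an equation of degree at least two on the factor $\mathbb P^n$. Specialize this equation to a $2\times2$ determinant with one row of bidegree $(1,0)$. The resulting threefold has a small resolution in $\mathbb P^n\times\mathbb P^1\times\mathbb P^1$, which is elliptic over $\mathbb P^1\times\mathbb P^1$.

## References

[1] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. **141** (2005).

[2] L. Anderson, X. Gao, J. Gray, S.-J. Lee, *Fibrations in CICY threefolds*, arXiv:1708.07907.

[3] L. Anderson, J. Gray, R. Nally, W. Taylor, *An elliptic approach to Reid's fantasy*, arXiv:2606.08427.

[4] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. **23** (2010).

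[5] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS **129** (2019).

[6] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS **58** (1983).

[7] S. Diverio, C. Fontanari, D. Martinelli, *Rational curves on fibered Calabi–Yau manifolds*, Doc. Math. **24** (2019).

[8] T. Ekedahl, T. Johnsen, D. E. Sommervoll, *Isolated rational curves on K3-fibered Calabi–Yau threefolds*, Manuscripta Math. **99** (1999).

[9] H. Esnault, E. Viehweg, *Lectures on Vanishing Theorems*, Birkhäuser, 1992.

[10] R. Friedman, *Simultaneous resolution of threefold double points*, Math. Ann. **274** (1986).

[11] R. Friedman, *The $\partial\bar\partial$-lemma for general Clemens manifolds*, arXiv:1708.00828.

[12] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS **114** (2011).

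[13] F. Greer, *Modular forms from Noether–Lefschetz theory*, Algebra Number Theory **14** (2020).

[14] T. Harima, J. Migliore, U. Nagel, J. Watanabe, *The weak and strong Lefschetz properties for Artinian K-algebras*, J. Algebra **262** (2003).

[15] Y.-C. Huang, W. Taylor, *Fibration structure in toric hypersurface Calabi–Yau threefolds*, arXiv:1907.09482.

[16] S. Katz, *On the finiteness of rational curves on quintic threefolds*, Compos. Math. **60** (1986).

[17] S. Keel, J. McKernan, *Rational curves on quasi-projective surfaces*, Mem. Amer. Math. Soc. **140** (1999).

[18] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[19] P. Lu, G. Tian, *The complex structure on a connected sum of $S^3\times S^3$ with trivial canonical bundle*, Math. Ann. **298** (1994).

[20] A. Patel, E. Riedl, D. Tseng, *Moduli of linear slices of high degree smooth hypersurfaces*, Algebra Number Theory **18** (2024).

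[21] M. Reid, *The moduli space of 3-folds with $K=0$ may nevertheless be irreducible*, Math. Ann. **278** (1987).

[22] M. Rossi, *Geometric transitions*, arXiv:math/0412514.

[23] C. Voisin, *Densité du lieu de Noether–Lefschetz pour les sections hyperplanes des variétés de Calabi–Yau de dimension 3*, Internat. J. Math. **3** (1992).

[24] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.

[25] C. T. C. Wall, *Classification problems in differential topology V*, Invent. Math. **1** (1966).

[26] C. Xu, *Strong rational connectedness of surfaces*, arXiv:0810.2597.
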